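# Conformal removability is a countable chain condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact planar set is conformally removable if and only if it does not contain uncountably many pairwise disjoint compact sets that are non-negligible in the sense of Ahlfors and Beurling. Every non-removable set contains a Cantor set of zero area that is mapped to a set of positive area by a homeomorphism conformal off that Cantor set. Conformal removability therefore coincides with removability for continuous $W^{1,2}$ functions, is local, and is preserved by countable compact unions. A Jordan curve is determined by its conformal welding exactly when it is removable.

## 1. Introduction

Let $K\subset\mathbb C$ be compact. We write $|K|$ for its area and call $K$ *null* if $|K|=0$. A *continuum* is a compact connected set with more than one point.

- $K$ is **conformally removable** if every homeomorphism of $\widehat{\mathbb C}$ that is conformal off $K$ is Möbius.
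- Let $X(K)$ be the space of real, continuous, compactly supported functions on $\mathbb C$ that belong to $W^{1,2}(\mathbb C\setminus K)$. Then $K$ is **Sobolev removable** if $X(K)\subset W^{1,2}(\mathbb C)$.
- $K$ is **negligible** if every holomorphic function on $\widehat{\mathbb C}\setminus K$ with finite Dirichlet integral is constant. These are the NED sets of Ahlfors and Beurling [AB]. No continuity across $K$ is required here.

### Previous results

Sobolev removability implies conformal removability. The converse is a conjecture going back to Jones [J] and Jones–Smirnov [JS], and it was still recorded as open in October 2026 [BG].

Sufficient conditions for removability are given in [J, JS] and unified by Ntalampekos's CNED condition [N3]. Known non-removable sets include sets of positive area, flexible curves [B1], certain product sets [W], the Sierpiński gasket [N1] and all Sierpiński carpets [N2].

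The following related problems are discussed in [B1, B2, Y1, Y2, R].

1. Is removability local, and is a union of two removable sets removable?
2. Can every non-removable set be mapped to positive area by a homeomorphism conformal off the set?
3. Must a Jordan curve that is determined by its welding be removable?

Rodriguez [R] settled problems 2 and 3 for flexible curves. Problem 3 is not a tautology, since a non-Möbius homeomorphism conformal off a curve can map that curve onto itself [Y2].

As reported in [CS], OpenAI recently proved that circle domains with removable boundary are rigid. Theorem 1.10 of [CS] obtains rigidity assuming only that the compact subsets of the point boundary components are removable.

### Results

**Theorem A.** *For a compact set $K\subset\mathbb C$ the following are equivalent.*

- *(a) $K$ is not conformally removable.*
- *(b) $K$ is not Sobolev removable.*
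- *(c) $K$ contains uncountably many pairwise disjoint non-negligible compact sets.*
- *(d) Some nonconstant continuous function $\widehat{\mathbb C}\to\mathbb C$ is holomorphic off $K$ with finite Dirichlet integral there.*
- *(e) There are a null Cantor set $C\subset K$ and a homeomorphism $f$ of $\widehat{\mathbb C}$, conformal off $C$, with $|f(C)|>0$.*

**Corollary B.** *A Jordan curve is determined by its conformal welding, up to Möbius maps, if and only if it is conformally removable.*

**Corollary C.** *If $K$ is conformally removable and $W\subset\mathbb C$ is open, then every continuous injection $W\to\mathbb C$ that is holomorphic off $K$ is holomorphic. A compact set that is a countable union of removable compact sets is removable.*

**Corollary D.** *A compact set containing uncountably many pairwise disjoint continua is not conformally removable.*

Corollary D contains the carpet theorem of [N2] and applies to every indecomposable continuum.

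To my knowledge, criterion (c), the reduction to Cantor subsets, the positive-area statement (e) and Corollary B are new. I have seen only an excerpt of [CS] and have not seen the OpenAI manuscript. They may overlap with (a)⇔(b) and its consequences, most plausibly for totally disconnected sets, and I claim no priority for any such overlap. Nothing from them is used below.

### Method

The starting point is Dubashinskiy's treatment of interpolation by periods [D]. There, periods around holes are represented by Dirichlet functions that are constant on the holes [D, §§2.2, 2.4]. The value on a hole is estimated by integrating over circles that meet it, and is then propagated along chains of holes [D, §§3.1, 5.2]. A related duality is due to Hedberg [H].

We apply this method with holes that we are free to choose inside $K$. In §3 one singularity is split into uncountably many disjoint ones. In §4 each continuum is replaced by finitely many small disjoint holes, and in the limit by a totally disconnected set. Averaging then restores continuity (§5). In §6 a fixed-point choice of conductivities produces the homeomorphism. The last step adapts Schiffer's half-sum of two slit maps [S].

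### Standard tools

**(T1)** [AB] Negligible sets are null and totally disconnected. If $E$ is totally disconnected and not negligible, then $\widehat{\mathbb C}\setminus E$ carries an injective meromorphic function that is not Möbius.

**(T2)** [AIM, Chapters 4–5] Let $\mu$ be compactly supported with $\|\mu\|_\infty<1$. The equation $\bar\partial f=\mu\,\partial f$ has a unique $W^{1,2}_{\rm loc}$ solution $f^\mu=z+O(1/z)$, and it is a quasiconformal homeomorphism. The value $f^\mu(z)$ is holomorphic in $\mu$, and its derivative at $0$ is given by the Cauchy transform $\mathcal C$. The $L^p$ norm of the Beurling transform $\mathcal B=\partial\mathcal C$ tends to $1$ as $p\to2$.

**(T3)** If $h=z+O(1/z)$ is univalent in $|z|>R$, the set it omits lies in $\overline B(0,2R)$.

**(T4)** A totally disconnected compact set does not disconnect any plane domain. It can be covered by finitely many arbitrarily small Jordan domains with disjoint closures.

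**(T5)** (Boundary bumping.) If $A$ is a proper closed subset of a continuum $Y$, every component of $A$ meets the boundary of $A$ relative to $Y$.

## 2. Periods and functions constant on holes

Write $du\wedge dv=(u_xv_y-u_yv_x)\,dx\,dy$. Smooth approximation gives

$$\int_{\mathbb C}du\wedge dv=0\qquad\text{for compactly supported }u\in W^{1,2}(\mathbb C)\text{ and }v\in W^{1,2}_{\rm loc}(\mathbb C).\tag{1}$$

For $u\in X(K)$ and $v\in W^{1,2}_{\rm loc}(\mathbb C)$, put

$$[u,v]=\int_{\mathbb C\setminus K}du\wedge dv.$$

The proof is organized around the following condition on $K$:

$$\int_{\mathbb C\setminus K}\nabla u\ne0\quad\text{for some }u\in X(K).\tag{$*$}$$

**Lemma 2.1.** *Suppose $(*)$ fails. Then $K$ is null and Sobolev removable. Moreover, let $g$ be continuous on an open set $W$ and holomorphic in $W\setminus K$, with $g'\in L^2(L\setminus K)$ for every compact $L\subset W$. Then $g$ is holomorphic in $W$.*

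*Proof.* A function $u\in C_c^\infty$ that equals $x$ near $K$ has $\int_{\mathbb C\setminus K}u_x=-|K|$. So $K$ is null.

For $u\in X(K)$ and $\chi\in C_c^\infty$ we have $\chi u\in X(K)$, hence $\int(\chi\nabla u+u\nabla\chi)=0$. Thus $u\in W^{1,2}(\mathbb C)$.

Apply this to cutoffs of $\operatorname{Re}g$ and $\operatorname{Im}g$. We get $g\in W^{1,2}_{\rm loc}(W)$ with $\bar\partial g=0$ almost everywhere, and Weyl's lemma applies. ∎

The integrability hypothesis holds automatically when $g$ is injective, since then $\int_{L\setminus K}|g'|^2\le|g(L)|$.

Let $\mathcal H$ be the Hilbert space of real $v\in W^{1,2}_{\rm loc}(\mathbb C)$ with $\nabla v\in L^2$, modulo constants, with inner product $\int\nabla h\cdot\nabla v$. For compact $E$ define

$$\mathcal A(E)=\{v\in C_c^\infty:\nabla v=0\text{ near }E\},\qquad N(E)=\mathcal A(E)^\perp\subset\mathcal H.$$

The space $N(E)$ increases with $E$.

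**Lemma 2.2.**

*(i) If $E_1\supset E_2\supset\cdots$ are compact, $h_n\in N(E_n)$ and $h_n\to h$, then $h\in N(\bigcap E_n)$.*

*(ii) If $N(E)\ne\{0\}$, then $E$ is not negligible.*

*Proof.* (i) Each element of $\mathcal A(\bigcap E_n)$ belongs to $\mathcal A(E_n)$ for large $n$.

(ii) Suppose $E$ is negligible and $h\in N(E)$. Testing against $C_c^\infty(\mathbb C\setminus E)$ shows that $h$ is harmonic off $E$.

Let $\gamma$ be a smooth Jordan curve in $\mathbb C\setminus E$. Take $v\in\mathcal A(E)$ equal to $1$ inside $\gamma$ and to $0$ beyond a thin outer collar of $\gamma$. Green's formula gives

$$0=\langle h,v\rangle=-\int_\gamma *dh.$$

So all periods of $*dh$ vanish, and $h=\operatorname{Re}g$ for a holomorphic function $g$ on $\mathbb C\setminus E$. Its Dirichlet integral is finite, so $g$ is holomorphic at $\infty$ and therefore constant. Since $E$ is null, $h=0$ in $\mathcal H$. ∎

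## 3. Splitting a continuous singularity

**Proposition 3.1.** *Condition $(*)$ implies (c).*

*Proof.* Fix $u$ as in $(*)$. For bounded continuous $\varphi:\mathbb R\to\mathbb R$, put

$$u_\varphi(z)=\int_0^{u(z)}\varphi(t)\,dt,\qquad E_\varphi=K\cap u^{-1}(\operatorname{supp}\varphi).$$

Then $u_\varphi\in X(K)$. Define $h_\varphi\in\mathcal H$ by $\langle h_\varphi,v\rangle=[u_\varphi,v]$. It is linear in $\varphi$. Taking $v$ equal to $x$ or $y$ near $\operatorname{supp}u$ shows that $h_1\ne0$.

*Step 1: $h_\varphi\in N(E_\varphi)$.* Let $v\in\mathcal A(E_\varphi)$. Choose $\chi\in C_c^\infty$ equal to $1$ near $E_\varphi$, with $\nabla v=0$ on $\operatorname{supp}\chi$. Then $[\chi u_\varphi,v]=0$.

The function $u_\varphi$ is constant near each point of $K\setminus E_\varphi$. Hence $(1-\chi)u_\varphi\in W^{1,2}(\mathbb C)$, and $d((1-\chi)u_\varphi)\wedge dv$ vanishes on $K$. By (1), $[(1-\chi)u_\varphi,v]=0$.

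*Step 2: splitting.* Fix continuous $1$-periodic functions $\rho_0,\rho_1$ with mean one and disjoint supports. We claim that

$$h_{\varphi\,\rho_i(n\,\cdot)}\to h_\varphi\quad\text{in }\mathcal H\text{ as }n\to\infty,\qquad i=0,1.\tag{2}$$

The functions $\psi_n(t)=\varphi(t)(\rho_i(nt)-1)$ are uniformly bounded, and their primitives from $0$ tend to zero locally uniformly. So $\|u_{\psi_n}\|_\infty\to0$.

Let $\chi\in C_c^\infty$ equal $1$ near $K$, with $0\le\chi\le1$. By (1), $[u_{\psi_n},v]=[\chi u_{\psi_n},v]$. Therefore

$$\|h_{\psi_n}\|\le\|\psi_n\|_\infty\|\chi\nabla u\|_{L^2(\mathbb C\setminus K)}+\|u_{\psi_n}\|_\infty\|\nabla\chi\|_2 .$$

Let $n\to\infty$, and then shrink the support of $\chi$ to $K$. This proves (2).

*Step 3: iteration.* Using (2), choose functions $\varphi_\sigma$ indexed by finite binary words, starting with $\varphi_\emptyset=1$. We require that $\varphi_{\sigma0}$ and $\varphi_{\sigma1}$ have disjoint supports contained in $\operatorname{supp}\varphi_\sigma$, and that

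$$\|h_{\varphi_{\sigma i}}-h_{\varphi_\sigma}\|\le4^{-|\sigma|-1}\|h_1\|.$$

Along each infinite binary sequence $\xi$ these vectors converge to a nonzero limit. By Lemma 2.2, the set $\bigcap_nE_{\varphi_{\xi|n}}\subset K$ is not negligible. Different sequences give disjoint sets. ∎

## 4. Breaking a continuum into small holes

**Proposition 4.1.** *Every null continuum contains a totally disconnected compact set that is not negligible.*

For $v\in\mathcal H$, fix the additive constant and let $v_r(z)$ be the mean of $v$ over $B(z,r)$. Put $v^*(z)=\lim_{r\to0}v_r(z)$ wherever a finite limit exists. Note that

$$\omega_v(r):=\sup_z\|\nabla v\|_{L^2(B(z,r))}\to0\qquad(r\to0).$$

The functions $v_r$ are $C^1$ and converge to $v$ in $W^{1,2}_{\rm loc}$. Consider the circles with a given centre, or the horizontal lines, or the vertical lines. By Fubini's theorem, a sequence of the $v_r$ converges in $W^{1,2}_{\rm loc}$, hence locally uniformly, on almost every such curve. This gives:

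**(AC)** On almost every such curve, $v$ has a locally absolutely continuous representative whose derivative is bounded by $|\nabla v|$ and which equals $v^*$ wherever $v^*$ exists.

We say that $v$ is *constant on* a continuum $Q$ if $v^*$ exists at every point of $Q$ and has a single value $v(Q)$ there. The next estimate is the circle argument of [D, §3.1].

**Lemma 4.2.** *If $v$ is constant on $Q$, $z\in Q$ and $0<r\le\frac12\operatorname{diam}Q$, then*

$$|v_r(z)-v(Q)|\le4\|\nabla v\|_{L^2(B(z,r))}.\tag{3}$$

*Proof.* Every circle $\partial B(z,t)$ with $t<r$ meets $Q$. By (AC), for almost every such $t$ we have $|v-v(Q)|\le\int_{\partial B(z,t)}|\nabla v|$ almost everywhere on the circle. Integrating gives

$$\int_{B(z,r)}|v-v(Q)|\le2\pi r\int_{B(z,r)}|\nabla v|.$$

Now use Cauchy–Schwarz and $2\sqrt\pi<4$. ∎

Let $\mathcal L(Q)\subset\mathcal H$ be the subspace of functions constant on $Q$. It is closed. Indeed, normalize a convergent sequence so that it also converges in $L^2_{\rm loc}$. By (3) its values on $Q$ are bounded. Along a subsequence (3) passes to the limit, and then we let $r\to0$.

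The space $\mathcal L(Q)$ contains $\mathcal A(Q)$ and is not all of $\mathcal H$. Hence $M(Q):=\mathcal L(Q)^\perp$ satisfies

$$\{0\}\ne M(Q)\subset N(Q),\qquad M(Q)\subset M(Q')\ \text{ if }Q\subset Q'.$$

**Lemma 4.3.** *Let $Y$ be a null compact set, $v\in\mathcal H$ and $d>0$. Let $Z$ be the union of all continua in $Y$ of diameter at least $d$ on which $v$ is constant. Then $v$ is constant on every continuum contained in $Z$.*

*Proof.* By (3), $|v_r-v^*|\le4\omega_v(r)$ on $Z$ for $r\le d/2$. So $v^*$ is continuous on $Z$.

Almost every horizontal or vertical line $L$ satisfies (AC) and meets $Y$ in a set of length zero. For such a line, $v^*(Z\cap L)$ has length zero. Choose countable dense families of these lines in both directions.

Every continuum meets one of the chosen lines, and every value in $v^*(Z)$ is taken on a whole continuum in $Z$. Thus $v^*(Z)$ has length zero, so its connected subsets are points. ∎

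**Lemma 4.4.** *Let $Y$ be a null continuum and $\delta>0$. Let $\mathcal S$ be the set of finite sums $\sum h_j$ with $h_j\in M(Q_j)$, where the $Q_j\subset Y$ are pairwise disjoint continua of diameter at most $\delta$. Then $M(Y)\subset\overline{\mathcal S}$.*

*Proof.* Call a subcontinuum of $Y$ *small* if its diameter is at most $\delta$. We first show that

$$\mathcal S+M(Q)\subset\overline{\mathcal S}\qquad\text{for every small }Q.\tag{4}$$

Let $s=\sum h_j\in\mathcal S$ and $W=\bigcup Q_j$. If $Q\cap W=\emptyset$, there is nothing to prove. Otherwise, let $V$ be the linear span of the spaces $M(Q_j)$ and of the spaces $M(Q')$ for all continua $Q'\subset Q\setminus W$.

Finitely many such $Q'$ can be replaced by the components of their union. These components are small, pairwise disjoint and disjoint from $W$. Hence $s\in V\subset\mathcal S$. It now suffices to show that $M(Q)\subset\overline V$, that is, $V^\perp\subset\mathcal L(Q)$.

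Let $v\in V^\perp$. Then $v$ is constant on each $Q_j$ and on each continuum in $Q\setminus W$. Fix $z\in Q\setminus W$. For $0<\varepsilon<\operatorname{dist}(z,W)$, let $P_\varepsilon$ be the component of $z$ in

$$\{\zeta\in Q:\operatorname{dist}(\zeta,W)\ge\varepsilon\}.$$

By (T5), $P_\varepsilon$ contains a point at distance exactly $\varepsilon$ from $W$. These continua increase as $\varepsilon$ decreases, and $v^*=v^*(z)$ on all of them.

Let $P$ be the closure of their union. For all sufficiently small $r$, (3) gives $|v_r-v^*(z)|\le4\omega_v(r)$ on the union, and by continuity of $v_r$ on $P$. So $v$ is constant on $P$. Since $P$ meets some $Q_j$, the function $v$ is constant on $P\cup Q_j$.

Thus every point of $Q$ lies on a continuum in $Y$, of diameter at least $\min_j\operatorname{diam}Q_j$, on which $v$ is constant. Lemma 4.3 gives $v\in\mathcal L(Q)$, which proves (4).

By (4), $\overline{\mathcal S}+M(Q)\subset\overline{\mathcal S}$. By induction, $\overline{\mathcal S}$ contains the closed span of all $M(Q)$ with $Q$ small. Suppose $v$ is orthogonal to this span, so that it is constant on every small continuum.

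Put $d=\frac13\min(\delta,\operatorname{diam}Y)$. For $z\in Y$, the component of $z$ in $Y\cap\overline B(z,d)$ has diameter between $d$ and $2d$, by (T5). Lemma 4.3 gives $v\in\mathcal L(Y)$. So the closed span contains $M(Y)$. ∎

*Proof of Proposition 4.1.* Let $E_0$ be a null continuum, and take $h_0\in M(E_0)$ of norm one. Apply Lemma 4.4 repeatedly, at each stage to every summand.

We obtain compact sets $E_0\supset E_1\supset\cdots$, where for $n\ge1$ the set $E_n$ is a finite disjoint union of continua $Q_{n,j}$ of diameter at most $2^{-n}$. We also obtain vectors

$$h_n\in\sum_jM(Q_{n,j})\subset N(E_n),\qquad\|h_n-h_{n-1}\|\le4^{-n}.$$

Their limit is nonzero. The set $\bigcap E_n$ is totally disconnected, and by Lemma 2.2 it is not negligible. ∎

## 5. Averaging restores continuity

**Proposition 5.1.** *If (c) holds, then $K$ contains a null, totally disconnected compact set $C$ that satisfies $(*)$.*

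*Proof.* Let $\mathcal E$ be a family as in (c). Only countably many of its members have positive area, and we discard them. By Proposition 4.1 we may then pass to subsets and assume that all members are totally disconnected.

For $E\in\mathcal E$, (T1) gives a univalent map $f_E=z+O(1/z)$ on $\mathbb C\setminus E$ other than the identity. By (T3) and injectivity, $f_E$ is bounded on bounded sets. So $f_E-z$ is bounded and has finite Dirichlet integral.

A suitable constant multiple $g_E$ of $f_E-z$ therefore satisfies

$$|g_E|\le1,\qquad\|g_E'\|_{L^2(\mathbb C\setminus E)}\le1,\qquad g_E(\infty)=0,\qquad\operatorname{Re}g_E(z_0)\ge1/m$$

for some positive integers $z_0\notin K$ and $m$. Set $g_E=0$ on $E$.

Pass to an uncountable subfamily with the same $z_0$ and $m$. The Hausdorff metric on compact subsets of $K$ is separable. So, after discarding countably many members, $\mathcal E$ has no isolated points in this metric.

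For finite binary words $\sigma$, choose inductively $E_\sigma\in\mathcal E$ and compact neighbourhoods $V_\sigma$ of $E_\sigma$ such that:

- $V_{\sigma0}$ and $V_{\sigma1}$ are disjoint subsets of $V_\sigma$;
- $|V_\sigma|\le4^{-|\sigma|}$;
- $V_\sigma$ lies within distance $2^{-|\sigma|}$ of $K$, and its components have diameter at most $2^{-|\sigma|}$.

This is possible because the interior of $V_\sigma$ contains two distinct, hence disjoint, members of $\mathcal E$. Sufficiently thin closed neighbourhoods of them have the required properties.

Put $W_n=\bigcup_{|\sigma|=n}V_\sigma$ and $C=\bigcap W_n$. Then $C\subset K$ is compact, null and totally disconnected. Define

$$g_n=2^{-n}\sum_{|\sigma|=n}g_{E_\sigma}.$$

This function is bounded by $1$. It is holomorphic off $W_n$, with Dirichlet integral at most $1$ there.

Fix $z\in\mathbb C$ and $k$. Some disc $B(z,r)$ meets at most one $V_\sigma$ with $|\sigma|=k$. On this disc, for $n\ge k$, the function $g_n$ is the sum of a holomorphic function bounded by $1$ and a function bounded by $2^{-k}$. By the Schwarz lemma,

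$$|g_n(\zeta)-g_n(z)|\le2|\zeta-z|/r+2^{1-k}\qquad(\zeta\in B(z,r),\ n\ge k).$$

Take a subsequence that converges on a countable dense set. By this estimate it converges everywhere, and its limit $g$ is continuous.

By Montel's theorem and Fatou's lemma, $g$ is holomorphic on $\widehat{\mathbb C}\setminus C$ with finite Dirichlet integral. Also $g(\infty)=0$ and $\operatorname{Re}g(z_0)\ge1/m$. If $(*)$ failed for $C$, then Lemma 2.1 and Liouville's theorem would make $g$ constant. ∎

## 6. Constructing the homeomorphism

**Proposition 6.1.** *Let $C$ be a null, totally disconnected compact set satisfying $(*)$. Then there is a homeomorphism $f$ of $\widehat{\mathbb C}$, conformal off $C$, with $|f(C)|>0$.*

After scaling, $C\subset\mathbb D$. Put $\Omega=\mathbb C\setminus C$. In this section the bracket $[\cdot,\cdot]$ refers to $C$.

By (T4), choose finite families $\mathcal D_1,\mathcal D_2,\dots$ of Jordan domains with the following properties. The members of $\mathcal D_n$ meet $C$, have disjoint closures, and have maximal diameter tending to zero. Their union $U_n$ satisfies

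$$C\subset U_{n+1}\Subset U_n\Subset\mathbb D.$$

For $z\in C$, let $D_n(z)$ be the member of $\mathcal D_n$ containing $z$.

### 6.1. Images of points of $C$

Let $F=\alpha z+O(1/z)$, with $\alpha\ne0$, be univalent on $\Omega$. For $D\in\mathcal D_n$, let $F[D]$ be the closed Jordan region bounded by $F(\partial D)$.

By (T4), $F(\Omega\setminus\overline D)$ is connected. It is unbounded, so it lies outside $F[D]$. Since $F$ is open, the connected set $F(\Omega\cap D)$ lies inside. Consequently the regions $F[D]$ are nested or disjoint exactly as the domains $D$ are.

The sets

$$F[z]=\bigcap_nF[D_n(z)],\qquad z\in C,$$

are therefore compact, connected, pairwise disjoint, and disjoint from $F(\Omega)$. Put

$$\ell_F(z)=\operatorname{diam}F[z]=\lim_n\operatorname{diam}F(\partial D_n(z)).$$

The limit is decreasing, so each set $\{\ell_F\ge\delta\}$ is compact. If $\ell_F\equiv0$, then $F$ extends to a continuous injection of the sphere into itself, which is a homeomorphism.

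### 6.2. A compact class of pairs

Let $a:\mathbb C\to[\eta,1]$ be measurable, with $\eta>0$ and $a=1$ off $U_n$. Put $\nu=(1-a)/(1+a)$. For $\alpha\in\mathbb C$ and $p>2$ close to $2$, the contraction principle gives a unique $h\in L^p$ with

$$h=\nu\,\overline{(\alpha+\mathcal Bh)}.$$

Set $F^a_\alpha=\alpha z+\mathcal Ch$. This map is real-linear in $\alpha$. For fixed $\eta$ it depends continuously on $a\in L^\infty$, uniformly in $z$. It solves

$$\bar\partial F^a_\alpha=\nu\,\overline{\partial F^a_\alpha},$$

the standard complex form of the conductivity equation (see [AIM]).

This is also a Beltrami equation, with a coefficient of modulus at most $\|\nu\|_\infty<1$. By the uniqueness in (T2), $F^a_\alpha$ is a quasiconformal homeomorphism for every $\alpha\ne0$. It is holomorphic on every open set where $a=1$.

Write $F^a_\alpha=u+iv$ with $|\alpha|=1$. Then $v_y=au_x$ and $v_x=-au_y$, so the Jacobian equals $|\nabla v|^2/a$. By (T3),

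$$\int_{B(0,2)}\frac{|\nabla v|^2}{a}\le16\pi.\tag{5}$$

The function $v$ is open, so it obeys the maximum and minimum principles. For $z,z'\in\mathbb D$ and almost every $t\in(|z-z'|,1)$ it follows that

$$|v(z)-v(z')|^2\le2\pi t\int_{\partial B(z,t)}|\nabla v|^2.$$

Since $a\le1$, integrating against $dt/t$ gives

$$\int_{B(0,2)}|\nabla v|^2\le16\pi,\qquad|v(z)-v(z')|^2\log\frac1{|z-z'|}\le32\pi^2\quad(z\ne z'\text{ in }\mathbb D).\tag{6}$$

Let $\mathcal P$ be the set of pairs $\Phi=(F,G)$ of holomorphic functions on $\Omega$ such that, for every $\alpha=s+it\ne0$:

- $F_\alpha:=sF+tG$ is injective and equals $\alpha z+O(1/z)$ at infinity;
- $v_\alpha:=\operatorname{Im}F_\alpha$ extends to a continuous function in $W^{1,2}_{\rm loc}(\mathbb C)$, which satisfies (6) when $|\alpha|=1$.

Give $\mathcal P$ the topology of locally uniform convergence on $\Omega$. It is compact and metrizable, by (T3), (6) and the theorems of Montel, Hurwitz and Arzelà–Ascoli. Convergence in $\mathcal P$ implies weak convergence of each $v_\alpha$ in $W^{1,2}_{\rm loc}(\mathbb C)$.

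The same argument applies to conductivities $a_n$ with $a_n=1$ off $U_n$, whatever their positive lower bounds. A subsequence of $(F_1^{a_n},F_i^{a_n})$ converges locally uniformly on $\Omega$ to a member of $\mathcal P$, and the imaginary parts converge weakly in $W^{1,2}_{\rm loc}(\mathbb C)$.

### 6.3. Flatness

Let $T\subset C$ be compact. We say that $v\in W^{1,2}_{\rm loc}(\mathbb C)$ is **flat off $T$** if $[w,v]=0$ for every $w\in X(C)$ that vanishes near $T$.

A pair in $\mathcal P$ is flat off $T$ if all its functions $v_\alpha$ are. It suffices to check two real-linearly independent values of $\alpha$. Condition $(*)$ says exactly that the pair

$$\Phi_{\rm id}=(z,iz)$$

is not flat off $\emptyset$.

**Lemma 6.2.** *Let $v\in W^{1,2}_{\rm loc}(\mathbb C)$ be continuous and flat off $S\cup T$, where $S,T\subset C$ are compact. If every level set of $v$ meets $S$ in a countable set, then $v$ is flat off $T$.*

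*Proof.* Let $w\in X(C)$ vanish near $T$. The compact set $Z=(w,v)(S)\subset\mathbb R^2$ has countable horizontal sections, so it is null.

Choose smooth functions $\psi_j:\mathbb R^2\to[0,1]$ that vanish near $Z$ and tend to $1$ pointwise off $Z$. Put

$$w_j(z)=\int_0^{w(z)}\psi_j(s,v(z))\,ds.$$

Then $w_j\in X(C)$, it vanishes near $T$, and $dw_j\wedge dv=\psi_j(w,v)\,dw\wedge dv$ on $\Omega$.

Near each point of $S$, the function $w_j$ is a smooth function of $v$ alone. So $w_j\in W^{1,2}_{\rm loc}(O)$ for some open $O\supset S$. Take $\chi\in C_c^\infty(O)$ equal to $1$ near $S$. Then $[\chi w_j,v]=0$ by (1), because $C$ is null. Also $[(1-\chi)w_j,v]=0$ by hypothesis. Hence

$$\int_\Omega\psi_j(w,v)\,dw\wedge dv=0.$$

The Jacobian of the Sobolev map $(w,v)$ vanishes almost everywhere on the preimage of $Z$. To see this, cover almost all of $\Omega$ by countably many sets on which the map is Lipschitz, and apply the area formula. Dominated convergence now gives $[w,v]=0$. ∎

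For $\Phi=(F,G)\in\mathcal P$ and $\delta>0$, define

$$S_\delta(\Phi)=\{z\in C:\max(\ell_F(z),\ell_G(z))\ge\delta\}.$$

**Lemma 6.3.** *If $\Phi$ is flat off $S_\delta(\Phi)\cup T$, with $T\subset C$ compact, then $\Phi$ is flat off $T$.*

*Proof.* The region $F_\alpha[D]$ lies in the convex hull of $F_\alpha(\partial D)$, and $v_\alpha$ is continuous. So $F_\alpha[z]$ is a point or a horizontal segment at height $v_\alpha(z)$.

A line contains only countably many disjoint nondegenerate segments. Hence each level set of $v_\alpha$ meets $\{\ell_{F_\alpha}>0\}$ in a countable set.

Each of the numbers $\ell_F(z)$, $\ell_G(z)$, $\ell_{F+G}(z)$ is at most the sum of the other two. At a point of $S_\delta(\Phi)$, at least two of them are therefore at least $\delta/2$. So $S_\delta(\Phi)$ is covered by the three compact sets

$$\{\ell_{F_\alpha}\ge\delta/2\}\cap\{\ell_{F_\beta}\ge\delta/2\},\qquad\alpha\ne\beta\ \text{ in }\{1,i,1+i\}.$$

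The pair $\Phi$ is flat off the union of these sets and $T$. Remove the three sets one at a time. For each of them, Lemma 6.2 applies to both $v_\alpha$ and $v_\beta$, and $\alpha,\beta$ are real-linearly independent. ∎

### 6.4. Choosing the scales

For a pair $\Phi=(F,G)$, put

$$\operatorname{osc}(\Phi,D)=\max\{\operatorname{diam}F(\partial D),\operatorname{diam}G(\partial D)\},$$

$$R(\Phi,m,\delta)=\{z\in C:\operatorname{osc}(\Phi,D_m(z))\ge\delta\}.$$

For $\Phi\in\mathcal P$, the compact sets $R(\Phi,m,\delta)$ decrease to $S_\delta(\Phi)$ as $m\to\infty$. Since $\mathcal D_m$ is finite, for fixed $m$ and $\delta$ we have

$$\Phi_n\to\Phi\quad\Longrightarrow\quad R(\Phi_n,m,\delta)\subset R(\Phi,m,\delta)\ \text{ for large }n.\tag{7}$$

Given integers $m_1<\dots<m_k$, define

$$T_k(\Phi)=\bigcup_{j=1}^kR(\Phi,m_j,1/j),\qquad\mathcal F_k=\{\Phi\in\mathcal P:\Phi\text{ is flat off }T_k(\Phi)\}.$$

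In particular, $T_0(\Phi)=\emptyset$.

**Lemma 6.4.** *There are a closed neighbourhood $\mathcal V$ of $\Phi_{\rm id}$ in $\mathcal P$ and integers $m_1<m_2<\cdots$ such that $\mathcal F_k\cap\mathcal V=\emptyset$ for all $k$.*

*Proof.* The set $\mathcal F_0$ is closed and omits $\Phi_{\rm id}$. Choose $\mathcal V$ disjoint from it.

Suppose that $m_1,\dots,m_{k-1}$ have been chosen and that no choice of $m_k$ works. Then for every large $m$ there is $\Phi_m\in\mathcal V$ that is flat off

$$T_{k-1}(\Phi_m)\cup R(\Phi_m,m,1/k).$$

Pass to a subsequence converging to some $\Phi\in\mathcal V$.

Let $w\in X(C)$ vanish near $T_{k-1}(\Phi)\cup S_{1/k}(\Phi)$. Then $w$ also vanishes near $R(\Phi,l,1/k)$ for some $l$. By (7), for large $m$ in the subsequence,

$$T_{k-1}(\Phi_m)\subset T_{k-1}(\Phi),\qquad R(\Phi_m,m,1/k)\subset R(\Phi_m,l,1/k)\subset R(\Phi,l,1/k).$$

So $w$ has zero bracket with the imaginary parts of $\Phi_m$, and by weak convergence with those of $\Phi$.

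Thus $\Phi$ is flat off $T_{k-1}(\Phi)\cup S_{1/k}(\Phi)$. Lemma 6.3 gives $\Phi\in\mathcal F_{k-1}\cap\mathcal V$, a contradiction. ∎

Fix these scales. The next lemma uses a conductivity that is tiny near $C$, except where the maps oscillate too much. There it is raised to $1$, which makes the maps holomorphic.

**Lemma 6.5.** *For every $k\ge1$ there is $\Phi\in\mathcal F_k$ such that, for all $j\le k$ and $D\in\mathcal D_{m_j}$,*

$$\operatorname{osc}(\Phi,D)>2/j\quad\Longrightarrow\quad\Phi\text{ extends holomorphically to }D.\tag{8}$$

*Proof.* Fix $n>m_k$. Choose $\chi_n\in C_c^\infty(U_n)$ equal to $1$ near $C$, with $0\le\chi_n\le1$. Then choose $\eta_n\in(0,1)$ with

$$\sqrt{\eta_n}\,(1+\|\nabla\chi_n\|_2)\le1/n.$$

For $t=(t_D)\in[\eta_n,1]^{\mathcal D_{m_k}}$, let $a_t=t_D$ on $D\cap U_n$ and $a_t=1$ off $U_n$. Put $\Phi^t=(F_1^{a_t},F_i^{a_t})$.

For $D\in\mathcal D_{m_k}$ and $j\le k$, let $D^{(j)}\in\mathcal D_{m_j}$ be the domain containing $D$. Let $\Theta(t)_D$ be the point of $[\eta_n,1]$ nearest to

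$$\max_{j\le k}\big(j\cdot\operatorname{osc}(\Phi^t,D^{(j)})\big)-1.$$

The map $\Theta$ is a continuous self-map of a finite-dimensional cube. By Brouwer's theorem it has a fixed point. Let $a_n$ and $\Phi_n$ be the corresponding conductivity and pair. By §6.2, a subsequence of $\Phi_n$ converges to some $\Phi\in\mathcal P$. We work along this subsequence.

*Proof of (8).* Suppose $D\in\mathcal D_{m_j}$ and $\operatorname{osc}(\Phi,D)>2/j$. For large $n$, the fixed-point equation gives $a_n=1$ throughout $D$. Then $\Phi_n$ is holomorphic in $D$. It converges uniformly on $\partial D$, hence on $D$.

*Proof that $\Phi\in\mathcal F_k$.* Let $w\in X(C)$ vanish near $T_k(\Phi)$. Each $D\in\mathcal D_{m_k}$ falls into one of two cases.

- $C\cap D\subset T_k(\Phi)$. Then $w=0$ on $D\cap U_n$ for large $n$.
- $\operatorname{osc}(\Phi,D^{(j)})<1/j$ for all $j\le k$. Then $a_n=\eta_n$ on $D\cap U_n$ for large $n$.

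So for large $n$, the gradient of $\chi_nw$ vanishes almost everywhere outside $\{a_n=\eta_n\}$. Let $v^n$ be the imaginary part of either component of $\Phi_n$. By (1) and (5),

$$|[w,v^n]|=|[\chi_nw,v^n]|\le\big(\|\nabla w\|_{L^2(\Omega)}+\|w\|_\infty\|\nabla\chi_n\|_2\big)\sqrt{16\pi\eta_n}\to0.$$

By weak convergence, $\Phi$ is flat off $T_k(\Phi)$. ∎

### 6.5. Proof of Proposition 6.1

Take a pair from Lemma 6.5 for each $k$, and let $\Phi=(F,G)\in\mathcal P$ be a subsequential limit. None of these pairs lies in $\mathcal V$, so $\Phi\ne\Phi_{\rm id}$. By the maximum principle, $\Phi$ satisfies (8) for every $j$.

**Continuity.** Let $z\in C$. Either $\Phi$ extends holomorphically near $z$, or $\operatorname{osc}(\Phi,D_{m_j}(z))\le2/j$ for all $j$. In both cases $\ell_F(z)=\ell_G(z)=0$. Hence

$$p=F,\qquad q=-iG$$

extend to homeomorphisms of the sphere of the form $z+O(1/z)$.

These maps are different. If $p=q$, then $\operatorname{Re}F=\operatorname{Im}G$, so $F\in W^{1,2}_{\rm loc}(\mathbb C)$. Since $C$ is null, Weyl's lemma would give $F=z$ and $\Phi=\Phi_{\rm id}$.

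**Injectivity of $f=(p+q)/2$.** For distinct $z,z'\in\Omega$, put $A=F(z)-F(z')$ and $B=G(z)-G(z')$. Every $F_\alpha$ with $\alpha\ne0$ is injective, so $\operatorname{Im}(\bar AB)\ne0$.

The set of pairs of distinct points of a plane domain is connected, and this quantity is positive for $(z,z')=(2r,r)$ with $r$ large. So it is always positive, and

$$4|f(z)-f(z')|^2=|A-iB|^2=|A|^2+|B|^2+2\operatorname{Im}(\bar AB)>0.$$

Thus $f$ is univalent on $\Omega$. Also $\ell_f\le(\ell_F+\ell_G)/2=0$, so $f$ is a homeomorphism of the sphere by §6.1.

**Area.** Let $h$ be any of $p,q,f$. The expansion $h=z+O(1/z)$ and Green's formula give $|h(B(0,r))|=\pi r^2+o(1)$ as $r\to\infty$. Therefore

$$|h(C)|=\lim_{r\to\infty}\Big(\pi r^2-\int_{B(0,r)\setminus C}|h'|^2\Big).$$

The parallelogram identity now yields

$$|f(C)|=\tfrac12|p(C)|+\tfrac12|q(C)|+\tfrac14\int_\Omega|p'-q'|^2>0.\qquad∎$$

## 7. Proofs of the main results

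**Proof of Theorem A.** By Lemma 2.1, each of (a), (b) and (d) implies $(*)$. Proposition 3.1 gives $(*)\Rightarrow$ (c).

If (c) holds, Propositions 5.1 and 6.1 give (e) with $C$ compact, null and totally disconnected. Remove from $C$ the points near which $f$ is conformal. This does not change $|f(C)|$. The remaining compact set has no isolated points, so it is a Cantor set.

Finally, assume (e), and compose $f$ with a Möbius map so that $f=z+O(1/z)$. The map $f$ is not Möbius, which gives (a). The function $f-z$ gives (d). By Weyl's lemma $f\notin W^{1,2}_{\rm loc}(\mathbb C)$, while cutoffs of its real and imaginary parts lie in $X(C)\subset X(K)$. This gives (b). ∎

The proof also shows that $(*)$ is equivalent to (a)–(e).

**Proof of Corollary B.** We may assume that the curve $\Gamma$ lies in $\mathbb C$. The curves with the same welding as $\Gamma$ are exactly its images under sphere homeomorphisms conformal off $\Gamma$. So removability implies uniqueness.

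If $\Gamma$ is null and not removable, Theorem A(e) gives such an image with positive area. This is not a Möbius image of $\Gamma$.

For $|\Gamma|>0$ we include a dimension count for completeness (compare [Y1]). Let $\psi_\pm:\mathbb D\to\Omega_\pm$ be Riemann maps onto the two complementary components. Suppose that every homeomorphism $f$ conformal off $\Gamma$ maps $\Gamma$ onto a Möbius image of $\Gamma$. Then

$$f|_{\Omega_+}=M\circ\psi_\pm\circ A\circ\psi_+^{-1}$$

for some choice of sign, some Möbius map $M$ and some $A\in\operatorname{Aut}(\mathbb D)$. These are two smooth families with nine real parameters each. So for fixed distinct finite points $z_1,\dots,z_5\in\Omega_+$, the vectors $(f(z_j))_{j\le5}$ form a null set in $\widehat{\mathbb C}^5$.

On the other hand, consider the holomorphic map $\mu\mapsto(f^\mu(z_j))_{j\le5}$ on the unit ball of $L^\infty(\Gamma)$. By (T2), its derivative at $0$ is

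$$\mu\mapsto\Big(\frac1\pi\int_\Gamma\frac{\mu(\zeta)}{z_j-\zeta}\,dA(\zeta)\Big)_{j\le5}.$$

The five kernels are linearly independent in $L^1(\Gamma)$, so this derivative is onto $\mathbb C^5$. The vectors therefore fill an open set, a contradiction. ∎

**Proof of Corollary C.** If $K$ is removable, then $(*)$ fails, and the first statement follows from Lemma 2.1.

Now let $K=\bigcup K_n$ be compact, with each $K_n$ compact and removable. Then $K$ is null. Given $u\in X(K)$, let $Z\subset K$ be the compact set of points near which $u$ is not in $W^{1,2}$. Since $K$ is null, $u\in X(Z)$.

If $Z\ne\emptyset$, Baire's theorem gives a disc $B$ and an index $n$ with $\emptyset\ne Z\cap B\subset K_n$. For every $\chi\in C_c^\infty(B)$ we then have $\chi u\in X(K_n)\subset W^{1,2}(\mathbb C)$. This contradicts the definition of $Z$. So $K$ is Sobolev removable, and hence conformally removable. ∎

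**Proof of Corollary D.** By (T1), no continuum is negligible. So (c) holds. ∎
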